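\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\moo}{\mathcal{MET}^{\,sec\le 0}}
\newcommand{\mo}{\mathcal{MET}^{\,sec<0}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\conv}{conv}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Sec}[1]{\stepcounter{section}\section*{Section \thesection. #1}}
\begin{document}
\title{The Space of Nonpositively Curved Metrics\\ Need Not Be Locally Connected}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge12$ we construct a closed $n$-manifold with hyperbolic fundamental group whose space of nonpositively curved metrics is not locally connected. For large $n$ the manifold also carries a negatively curved metric. This answers two questions of Farrell and Ontaneda.
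\end{abstract}

\Sec{Introduction.}

For a closed smooth manifold $M$, let $\mo(M)\subset\moo(M)$ be the spaces of metrics of negative and of nonpositive sectional curvature, with the $C^\infty$ topology. Farrell and Ontaneda showed that in dimensions at least 10 the first space is empty or has infinitely many components \cite{FO1}. They proved the same for the second space when $\pi_1M$ is word hyperbolic \cite{FO2}.

These results are global. Locally $\mo(M)$ is an open set in a Fr\'echet space, but the local structure of $\moo(M)$ was unknown. In \cite[Questions 1 and 2]{FO2} it is asked whether $\moo(M)$ is locally contractible, and whether it is locally connected. Both answers are negative, even in the setting of that paper.

\medskip\noindent{\bf Main Theorem.} {\it For every $n\ge12$ there are a closed smooth $n$-manifold $M$ with word hyperbolic fundamental group, a convergent sequence $g_i\to g_\infty$ in $\moo(M)$, and a neighborhood $\cU$ of $g_\infty$ in $\moo(M)$, such that
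\begin{enumerate}
\item[(i)] the metrics $g_i$ lie in pairwise distinct connected components of $\cU$;
\item[(ii)] no metric in $\cU$ is negatively curved.
\end{enumerate}
For all sufficiently large $n$, one can choose $M$ so that it admits a negatively curved metric.}

\medskip\noindent{\bf Remarks.}

\noindent{\bf 1.} On a surface the condition $sec\le0$ is convex in the logarithm of the conformal factor. Spaces of nonnegatively curved surfaces are also locally well behaved \cite{BB}. We know of no earlier example in which a sectional curvature bound on a closed manifold defines a space of metrics that is not locally connected.

\noindent{\bf 2.} The components in \cite{FO1,FO2} come from the action of $DIFF(M)$. Ours are separated by a ratio of distances, and the pathology survives in the moduli space. For recent work on the global topology of that space see \cite{FJi}.

\medskip\noindent{\bf Corollary.} {\it For these manifolds, neither $\moo(M)$ nor $\moo(M)/DIFF(M)$ is locally connected, so neither is locally contractible. For large $n$, the subspace $\mo(M)$ is non-empty but not dense in $\moo(M)$.}

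\medskip The construction produces particular manifolds, and we have not estimated how large $n$ must be in the last assertion. The following remain open.

\medskip\noindent{\bf Questions.}\\
{\bf 1.} Does the Main Theorem hold for some real hyperbolic manifold?\\
{\bf 2.} Can $\moo(M)$ have uncountably many components?

\medskip There are two obstacles. The first is to find a rigid feature of a nonpositively curved metric when $\pi_1M$ is hyperbolic, so that the flat torus theorem gives nothing. We use flat squares indexed by the flags of a finite affine plane. A spectral estimate shows that they remain flat in every nearby nonpositively curved metric. This leads to Theorem \ref{enc}, which is the main tool. It says that any finite configuration of points, totally geodesic pieces and partial isometries in a nonpositively curved ball can be placed in a closed manifold so that it persists under perturbation.

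The second obstacle is to obtain infinitely many constraints from one finite configuration. Ours forces a zero of the curvature at one point of a geodesic and propagates it in steps of length $\epsilon$. If a step lands on a certain marked point, the zero spreads to a place where the curvature is negative. This excludes the values $\epsilon=1/k$, while the values $1/(k+\frac12)$ do occur.

Several ideas come from elsewhere. The spectral estimate belongs to the circle of Garland's method \cite{G,IN} and resembles local testability arguments on square complexes \cite{D}. Encoding by incidences is in the spirit of Mn\"ev \cite{Mn}. Slow interpolation of metrics is used as in \cite{FJ}. The negatively curved analogue of Lemma \ref{ext} is due to Wang and Zhu \cite{WZ}. We obtain closed manifolds from Ontaneda's hyperbolization \cite{O}.

Section 1 contains the tools and the statement of Theorem \ref{enc}. Section 2 deduces the Main Theorem from it. Sections 3 and 4 prove Theorem \ref{enc}, except for the existence of a negatively curved metric, which is in Appendix A.

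\Sec{Preliminaries.}

\subsection*{A. Conventions and Known Facts.}

A metric on a manifold with boundary is assumed to be defined, with the same curvature sign, slightly beyond the boundary. A smooth function is {\it strictly convex} if its Hessian is positive definite. The letters $c,C$ denote positive constants.

For a metric $G_\sigma+f^2d\sigma^2$ put $\nu=\p_\sigma/f$ and $S=\p_\sigma G/2f$. For $X,Y$ tangent to a slice,
\begin{equation}\label{curv}
\begin{aligned}
R(X,Y,Y,X)&=R^{G}(X,Y,Y,X)-S(X,X)S(Y,Y)+S(X,Y)^2,\\
R(X,Y,\nu,X)&=\pm\big((\nabla_XS)(Y,X)-(\nabla_YS)(X,X)\big),\\
R(X,\nu,\nu,X)&=-f^{-1}\big(\Hess^Gf+\p_\sigma S\big)(X,X)+|SX|^2 .
\end{aligned}
\end{equation}
Every plane has an orthonormal basis $X,\ Y\cos\phi+\nu\sin\phi$. Also, for a plane $\Pi$,
\begin{equation}\label{conf}
e^{2\Phi}K_{e^{2\Phi}g}(\Pi)=K_g(\Pi)-\mathrm{tr}_\Pi\Hess\Phi-|(\nabla\Phi)^{\perp\Pi}|^2 .
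\end{equation}

\noindent{\bf Fact 1} \cite{GW}. {\it Let $C$ be a compact convex set in a simply connected nonpositively curved manifold with convex boundary. There is a smooth strictly convex function that is negative on $C$ and positive outside a prescribed neighborhood. In negative curvature, compact locally convex sets have arbitrarily small neighborhoods with smooth strictly convex boundary.}

\medskip\noindent{\bf Fact 2} \cite{CG}. {\it A closed convex set $C$ of dimension $d$ in a Hadamard manifold lies in a smooth $d$-dimensional submanifold whose second fundamental form vanishes along $C$.} Thus $C$ has tangent spaces at all its points. They are invariant under the curvature tensor, and isometries between such sets preserve sectional curvatures.

\medskip\noindent{\bf Fact 3} \cite[\S4]{CM}. {\it Let $H$ act isometrically on a Hadamard manifold with no fixed point at infinity. Every non-empty closed convex invariant set contains a minimal one. The union of all minimal ones is a convex product $C\times T$. The group acts trivially on $T$, and the minimal sets are the slices $C\times\{\zeta\}$.}

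\medskip\noindent{\bf Fact 4} \cite[\S11]{O}. {\it Let $(B,h)$ be a closed connected Riemannian manifold that bounds and has $Wh(\pi_1B)=0$. For arbitrarily large $R$ there is a compact negatively curved manifold with boundary $B=B\times\{R\}$ that has a collar $B\times[R,R+1]$ with metric $e^{2r}h+dr^2$.} For this use of Ontaneda's construction see also \cite{Be,N}.

\subsection*{B. Almost Convex Boundaries.}

A boundary is {\it almost convex} if at each point at most one principal curvature fails to be positive.

\begin{lem}\label{round}
Let a compact domain be defined by maxima and minima of smooth functions. Assume that at each boundary point the differentials of the active functions are all positive on some vector, and that one of the following holds.
\begin{enumerate}
\item[(a)] Only maxima occur, and the Hessians are positive definite on a common hyperplane.
\item[(b)] Besides maxima there is a single minimum of two terms, and all active functions are strictly convex.
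\end{enumerate}
Then the corners can be rounded so that the boundary is almost convex.
\end{lem}
\begin{proof}
Replace maxima and minima by $\frac12(\rho+\rho')\pm\vartheta(\rho-\rho')$, where $\vartheta$ is a convex smoothing of $|x|/2$. The Hessian is a convex combination of the two Hessians, plus or minus a nonnegative form of rank one. In both cases the final defining function has Hessian positive definite on a hyperplane.
\end{proof}

\begin{lem}\label{ext}
Let $N$ be compact and nonpositively curved, with almost convex boundary.
\begin{enumerate}
\item[(a)] A negatively curved collar can be attached so that the new boundary is strictly convex. The construction applies continuously to all nearby nonpositively curved metrics.
\item[(b)] If $\p N$ is strictly convex and $h$ is any metric on $\p N$, then a constant multiple of the metric extends over $\p N\times(0,\infty)$ with negative curvature, and has an end of the form $e^{2r}h+dr^2$.
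\end{enumerate}
\end{lem}
\begin{proof}
Write the metric beyond $\p N$ as $g_r+dr^2$, with second fundamental form $S_0$. There is a metric $h_0$ on $\p N$ such that, for independent $X,Y$,
$$h_0(X,X)S_0(Y,Y)+h_0(Y,Y)S_0(X,X)-2h_0(X,Y)S_0(X,Y)>0 .$$
At a point, choose $h_0$ so that $S_0$ has eigenvalues $1,\dots,1,\mu$ with $|\mu|<1$. The condition is linear in $h_0$, so a partition of unity applies.

Put $\varphi(r)=B\delta\int_0^{r/\delta}e^{1-1/x}dx$ and replace $g_r$ by $g_r+\varphi h_0$. On $(0,2\delta]$ we have $\varphi\le2\delta\varphi'$, $\varphi'\le2B$ and $\varphi''\ge\varphi'/4\delta$. Fix $B$ and let $\delta$ be small. The three expressions in \eqref{curv} change by
$$\le-c\varphi',\qquad O(\varphi'),\qquad\le-c\varphi'/\delta$$
respectively. Hence every sectional curvature is negative for $r>0$. Since $\varphi'(\delta)=B$, the level $r=\delta$ is strictly convex if $B$ is large. The same parameters work for nearby metrics. This gives (a).

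For (b), fix a family $\hat g_r$ equal to $g_r$ for small $r$ and to $h$ for $r\ge1$. By \eqref{curv} there is $a_0$ such that $e^{2u(r)}\hat g_r+dr^2$ is negatively curved wherever $u\ge0$, $u'\ge a_0$ and $u''\ge0$. Carry out (a) with $g_r$ in place of $h_0$ and with $B\ge4a_0$, and write $1+\varphi=e^{2u}$. At $r=\delta$ we have $u'\ge a_0$ and $u''>0$. Continue $u$ as a convex, eventually linear function. Then rescale and translate $r$.
\end{proof}

\begin{prop}\label{close}
Let $g_i\to g_\infty$ be nonpositively curved metrics on a compact connected manifold $N$ with hyperbolic fundamental group. Assume that $\p N$ is almost convex for $g_\infty$. Let $N^\sharp$ be the disc bundle of a flat Euclidean bundle of rank at least 3 over $N$, with fiber coordinate $\xi$.

Then $N^\sharp$ is a $\pi_1$-injective domain in a closed manifold $M$ with hyperbolic fundamental group. For large $i\le\infty$, the metrics $e^{2|\xi|^2}(g_i+|d\xi|^2)$ extend from a neighborhood of $N$ to a convergent sequence in $\moo(M)$. If $N^\sharp$ admits a negatively curved metric with strictly convex boundary, then $M$ can be chosen to admit a negatively curved metric.
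\end{prop}
\begin{proof}
Attach the collar of Lemma \ref{ext}(a). Negative curvature is an open condition, so a cutoff makes $g_i=g_\infty$ near the new boundary. Let $\chi\ge0$ be a convex function of the collar coordinate, supported there, with $\chi''>0$ where $\chi>0$. Put $\Phi=\chi+|\xi|^2$ and multiply the locally product metrics on the bundle by $e^{2\Phi}$. By \eqref{conf} they are nonpositively curved, and negatively curved where $\Phi>0$. A small sublevel set of $\Phi$ is a copy of $N^\sharp$ with strictly convex boundary. Cut off again so that all the metrics agree near $\p N^\sharp$.

As the rank is at least 3, $\pi_1\p N^\sharp=\pi_1N$. This group is torsion-free hyperbolic, so its Whitehead group vanishes \cite{BLR}. Apply Lemma \ref{ext}(b), glue in the manifold of Fact 4, and undo the scaling. A flat plane in $\tilde M$ would lie in one lift of $N^\sharp$, which is convex and Gromov hyperbolic. So there is none, and $\pi_1M$ is hyperbolic \cite[III.H.1.5]{BH}.

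For the last assertion, apply Lemma \ref{ext}(b) to the negatively curved metric with the same $h$, and take $R$ large enough for both.
\end{proof}

\subsection*{C. Necks.}

Let $P$ be a compact ball with convex boundary, embedded isometrically and totally geodesically in two nonpositively curved manifolds of the same dimension. The normal exponential maps give two metrics $g^0,g^1$ on $U=P\times D$, where $D$ is a small Euclidean disc.

\begin{lem}\label{neck}
After shrinking $D$, there is a nonpositively curved metric $G_\sigma+f^2d\sigma^2$ on some $U\times[0,L]$ with the following properties.
\begin{enumerate}
\item[(a)] It equals $g^0+d\sigma^2$ and $g^1+d\sigma^2$ near the two ends. The submanifold $P\times[0,L]$ is a totally geodesic Riemannian product, along which $df$ and $\p_\sigma G$ vanish.
\item[(b)] Along $P\times\{L/2\}$, a vector $X\in TU$ with $R(X,\p_\sigma)\p_\sigma=0$ is tangent to $P$.
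\item[(c)] Every compact convex set in the interior of $P$ has arbitrarily small compact neighborhoods $\{\phi\le0\}$ in $U$, with $\phi$ strictly convex for all $G_\sigma$.
\end{enumerate}
The construction applies continuously to all nearby data.
\end{lem}
\begin{proof}
Put $g^\theta=(1-\theta)g^0+\theta g^1$. For each of these metrics $P$ is totally geodesic, and the radius $r$ of $D$ is the distance to $P$. Write $X^\perp$ for the $D$-component of $X$, and put $\|X\|=r|X|+|X^\perp|$.

The form $\Hess^\theta r^2$ is the Lie derivative of $g^\theta$ along $r\p_r$, so it is affine in $\theta$. It is at least $2\,dr^2$, since $r$ is convex for $\theta=0,1$. It is also at least $|X^\perp|^2-Cr^2|X|^2$. Take $h$ strictly convex on $P$ and put $\mu=r^2(1+\delta h)$. In $\Hess\mu$ the cross term $4\delta r\,dr\,dh$ is bounded by $\frac12dr^2+C\delta^2r^2|X|^2$. Use the first lower bound with weight $\frac12$ and the second with weight a small multiple of $\delta$. For small $\delta$ and $r$ this gives
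\begin{equation}\label{hess}
\Hess^\theta\mu(X,X)\ge c\|X\|^2 .
\end{equation}

For orthonormal $X,Y$ put $E=\|X\|+\|Y\|$. Then $K_{g^\theta}(X,Y)\le CE^2$. Indeed, $K\le0$ on planes tangent to $P$. At such planes the first derivative of $K$ under a normal tilt vanishes by the Codazzi equation. Its first derivative under a normal displacement then vanishes by the second Bianchi identity.

Let $G_\sigma=e^{2\lambda(\sigma)\mu}g^{\theta(\sigma)}$ for $\sigma\in[0,1]$. Here $\theta$ goes from 0 to 1, and $\lambda\ge0$ is supported in $(0,1)$ and equals a large constant on the support of $\theta'$. By \eqref{conf} and \eqref{hess}, $K_{G_\sigma}(X,Y)\le-c\lambda E^2$. After shrinking $D$, \eqref{hess} also holds for $G_\sigma$, because $|d\mu(X)|\le Cr\|X\|$.

Let $\chi\ge0$ be supported in $(0,1)$ and equal to 1 at $\frac12$ and on the support of $\lambda$. Consider $G_\sigma+L^2(1+\chi\mu)^2d\sigma^2$. We have $|\lambda'|+|\theta'|\le C\sqrt\lambda$. Apart from the factor $\sqrt\lambda/L$, all components of $S$ are $O(r)$, and those tangent to $P$ are $O(r^2)$. With the same factor, components of $\nabla S$ having zero, one, or more normal indices are $O(r^2)$, $O(r)$, $O(1)$. So for large $L$, on the support of $\lambda$, \eqref{curv} gives
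$$R(X,Y,Y,X)\le-c\lambda E^2,\quad |R(X,Y,\nu,X)|\le\frac{C\sqrt\lambda}{L}E\|X\|,\quad R(X,\nu,\nu,X)\le-c\|X\|^2 .$$
The curvature is therefore nonpositive there for large $L$. Elsewhere $S=0$ and $1+\chi\mu$ is convex on slices, which suffices. Rescaling $\sigma$ gives (a) and (b). For (c), add a large multiple of $\mu$ to a function on $P$ supplied by Fact 1. All constants are locally uniform in the data.
\end{proof}

\subsection*{D. Patterns.}

A {\it pattern} is a finite set $V$ with a finite list of {\it relations} $(S,\psi,d)$, where $S\subset V$, the map $\psi:S\to V$ is injective, and $d\ge0$ is an integer. A {\it realization} in a Hadamard manifold is a family of points $(p_z)_{z\in V}$ such that, for every relation,
\begin{itemize}
\item $\conv\{p_z:z\in S\}$ has dimension at most $d$;
\item $p_z\mapsto p_{\psi z}$ extends to an isometry of this set onto $\conv\{p_{\psi z}:z\in S\}$.
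\end{itemize}

A {\it model} of the pattern consists of a compact nonpositively curved ball $Y$ with strictly convex boundary, distinct interior points $p_z$, and the following data for each relation: a $d$-ball $P$ with strictly convex boundary, and two totally geodesic isometric embeddings of $P$ in the interior of $Y$. For each $z\in S$, some interior point of $P$ must go to $p_z$ under the first embedding and to $p_{\psi z}$ under the second. Models {\it converge} if all these data converge smoothly.

\begin{thm}\label{enc}
Let $(p^i_z)$, $i\le\infty$, be a convergent sequence of models of a pattern on a ball $Y$, and let $n\ge\dim Y+7$. There are a closed $n$-manifold $M$ with hyperbolic fundamental group, metrics $g_i\to g_\infty$ in $\moo(M)$ for $i$ large, and a neighborhood $\cU$ of $g_\infty$, such that every $g\in\cU$ has a realization $(p_z(g))$ in $(\tilde M,g)$. Moreover:
\begin{enumerate}
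\item[(a)] The distances between the $p_z(g)$ are continuous in $g$. For $g=g_i$ they are those of the $i$-th model.
\item[(b)] $p_z(g)\to p_z(g_\infty)$ as $g\to g_\infty$. The map $p_z^\infty\mapsto p_z(g_\infty)$ extends to an isometry of convex hulls.
\item[(c)] No metric in $\cU$ is negatively curved.
\end{enumerate}
For all sufficiently large $n$, one can choose $M$ so that it admits a negatively curved metric.
\end{thm}

\Sec{Proof of the Main Theorem.}

\subsection*{A. The Models.}

Put $\theta(x)=e^{-1/x}$ for $x>0$ and $\theta(x)=0$ otherwise. Let
$$\epsilon=\epsilon_i=1/(i+\tfrac12),\qquad\delta=2\theta(3\sqrt\epsilon).$$
Treating $x\ge2\sqrt\epsilon$ and $x\le2\sqrt\epsilon$ separately gives $\delta+\theta(x+\epsilon)\le\frac32(\delta+\theta(x))$. Define $\alpha$ and $\gamma$ on four intervals by
$$\begin{array}{c|c|c}
&\gamma(x)&\alpha(x)\\\hline
[-3,4]&\delta\sin^2(\pi x/\epsilon)&\gamma(x)\\
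{}[7,14]&\delta\sin^2(\pi(x-10)/\epsilon)&\gamma(x)\\
{}[17,24]&\delta+\theta(x-20)&\gamma(x)\\
{}[27,34]&\delta+\theta(x-30)&\delta+\theta(x-30+\epsilon)
\end{array}$$
Extend them to $\R$ by multiplying these formulas by fixed cutoffs with disjoint supports. Then $0\le\gamma\le\alpha\le\frac32\gamma$. Both functions converge smoothly as $i\to\infty$, because $\delta$ decays faster than every power of $\epsilon$.

On $\R\times\R^4$, with coordinates $(x,w)$ and $r=|w|$, consider
$$(1+r^2)^2dx^2+|dw|^2+\tfrac13\sum_{a<b}c_{ab}(x)\,(w_adw_b-w_bdw_a)^2,$$
$$c_{12}=c_{34}=\alpha,\qquad c_{14}=c_{23}=2\gamma-\alpha,\qquad c_{13}=c_{24}=\gamma .$$
At $w=0$ the curvature operator of a slice is diagonal with entries $-c_{ab}$. Since $\gamma/2\le c_{ab}\le3\gamma/2$, the slices have curvature at most $-\gamma/4$ for small $r$. Nonnegativity gives $|c'_{ab}|^2\le C\gamma$. The three expressions in \eqref{curv} are thus $\le-\gamma/8$, $O(r\sqrt\gamma)$ and $\le-1$. So the metric is nonpositively curved for $r\le r_0$, with $r_0$ independent of $i$. For small $\lambda$ the function $r^2+\lambda x^2$ is strictly convex on the ball $Y=\{r^2+\lambda x^2\le40^2\lambda\}$.

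The sign changes of the $w_a$ are isometries, and so is $w\mapsto(w_3,w_4,w_1,w_2)$. Hence the following submanifolds are totally geodesic:
$$Q=\{w=0\},\quad P=\{w_3=w_4=0\},\quad P'=\{w_4=0\},\quad P_\Delta=\{w_1=w_3,\ w_2=w_4\}.$$
In their natural coordinates, $P$ and $P_\Delta$ have the metric
$$(1+r^2)^2dx^2+dw_1^2+dw_2^2+\tfrac13c(x)(w_1dw_2-w_2dw_1)^2,$$
with $c=\alpha$ and $c=\gamma$ respectively.

Fix a small $\rho>0$ and write $[x]=(x,0)$, $a_x=(x,\rho e_1)$, $b_x=(x,\rho e_2)$. The set $V$ labels the points in the following relations, together with their images. In each relation, $d$ is the dimension of the convex hull in the model.
\begin{enumerate}
\item For each interval $[x_0,x_1]$ below, take $S=\{[x_0],[x_1],a_{x_0},b_{x_0}\}$. The map $\psi$ goes from $P$ to $P_\Delta$ and translates $x$ as indicated:
$$[-1,2]\text{ and }[19,22]\text{ by }10;\qquad[8-\epsilon,13-\epsilon]\text{ and }[28-\epsilon,33-\epsilon]\text{ by }\epsilon-10 .$$
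\item Translate $[-2],[-1],[8-\epsilon],[9]$ along $Q$ by 20.
\item For $x=0,1,20$, exchange $[x\pm\frac13]$ while fixing $[x]$ and $a_x$. Do the same with $b_x$ in place of $a_x$.
\item Send $[1],a_1,b_1$ to $[20],a_{20},b_{20}$.
\item Mark the midpoints of the sides of the triangle $[0],a_0,b_0$. For each side, exchange its endpoints while fixing its midpoint. Also send the midpoints of the two sides at $[0]$ to $a_0$ and the third midpoint.
\item Take $\psi=id$ on the marked points of each of $Q,P,P',P_\Delta,Y$.
\end{enumerate}
The maps in 1 are isometries on neighborhoods of fixed size, by the table. The maps in 3 are reflections of totally geodesic surfaces with metric $(1+w^2)^2dx^2+dw^2$. The slices $x=0,1,20$ are totally geodesic because the $c_{ab}'$ vanish there. The first of them is flat and the other two are isometric, which accounts for 4 and 5. The marked points remain distinct when $i=\infty$. By Fact 1 we therefore have a convergent sequence of models of one pattern.

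\subsection*{B. The Excluded Values.}

Apply Theorem \ref{enc}, with $\dim Y=5$. It remains to prove part (i) of the Main Theorem.

Let $g\in\cU$. We now write $Q,P,P',P_\Delta,Y$ for the convex hulls in the realization for $g$. After shrinking $\cU$, part (b) of the theorem shows that their dimensions are exactly $1,3,4,3,5$, and that their tangent spaces along $Q$ are close to those of the limit model.

Parametrize $Q$ by arc length $x$, with $[0]$ at the origin. Let $\Pi(x)$ and $\Pi_\Delta(x)$ be the planes orthogonal to $Q$ in $P$ and in $P_\Delta$. Denote their curvatures by $-\alpha_g(x)$ and $-\gamma_g(x)$.

\begin{lem}\label{proj}
If $\gamma_g(x)=0$, then $\alpha_g(x)=0$.
\end{lem}
\begin{proof}
Since $TP'$ is a hyperplane in $TY$, the plane $\Pi_\Delta(x)$ has a basis $X,Z$ with $X\in TP'$. The operator $R(\cdot,X)X$ is semidefinite, so it annihilates $Z$. It is symmetric and preserves $TP'$, so it also annihilates the projection of $Z$ to $TP'$. Thus the projection of $\Pi_\Delta(x)$ to $TP'$ has zero curvature. Repeat the argument with the hyperplane $TP\subset TP'$. Both projections are nondegenerate, as in the model, and both preserve orthogonality to $Q$. The resulting plane is $\Pi(x)$.
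\end{proof}

Let $\ell(g)$ and $\ell'(g)$ be the coordinates of the points labelled $[1]$ and $[20]$, and put
$$\epsilon(g)=d\big([8-\epsilon],[9]\big)-d\big([-2],[-1]\big).$$
These are continuous functions on $\cU$, with $\epsilon(g_i)=\epsilon_i$ and $\ell(g_i)=1$.

Apply a forward translation from relation 1, then Lemma \ref{proj}, then the corresponding backward translation, and then the lemma again. By relation 2 the total displacement is $\epsilon(g)$ for both pairs of intervals. Hence
\begin{equation}\label{step}
\alpha_g(x)=0\ \Longrightarrow\ \alpha_g(x+\epsilon(g))=0\qquad\text{for }x\in[0,\ell]\cup[\ell',\ell'+\tfrac32].
\end{equation}
By relation 3, the directions to $a_x$ and $b_x$ span $\Pi$ at each of $[0],[1],[20]$. Relation 4 then gives $\alpha_g(\ell)=\alpha_g(\ell')$. By relation 5, a midsegment of the triangle $[0],a_0,b_0$ has half the length of the base. So this triangle is flat \cite[II.2.9--10]{BH}, and $\alpha_g(0)=0$.

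Shrink $\cU$ so that $|\epsilon(g)|<\frac14$ and $\alpha_g>0$ on $[\ell'+1,\ell'+\frac32]$. This is possible because $\theta>0$ on $[1,\frac32]$. Suppose that $\epsilon(g)=\ell(g)/k$ for a positive integer $k$. Then \eqref{step} gives $\alpha_g(\ell)=0$, and so $\alpha_g(\ell')=0$. Using \eqref{step} again produces a zero in $[\ell'+1,\ell'+\frac32]$, a contradiction.

The continuous function $\epsilon/\ell$ on $\cU$ therefore omits every value $1/k$. Its value at $g_i$ is $1/(i+\frac12)$. Thus the $g_i$ lie in distinct components of $\cU$, and the Main Theorem follows.\qed

\begin{proof}[Proof of the Corollary]
Only the moduli space needs comment. The isometry group $G$ of $g_\infty$ is finite, since $\pi_1M$ has trivial center. Take a small Ebin slice at $g_\infty$ \cite{E}, and let $\mathcal V\subset\cU$ be its nonpositively curved part. Then $\mathcal V/G$ is a neighborhood of $[g_\infty]$ in the moduli space.

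For large $i$ we have $g_i=\phi_i^*g_i'$, with $\phi_i\to id$ and $g_i'\to g_\infty$ in $\mathcal V$. The metrics $g_i$ and $g_i'$ are joined by a path in $\cU$, so the $g'_i$ lie in distinct components of $\mathcal V$. As $G$ is finite, their images meet infinitely many components of $\mathcal V/G$.
\end{proof}

\Sec{Construction of the Manifold in Theorem \ref{enc}.}

Add to the pattern three copies of the {\it identity relation} $(V,id,\dim Y)$. Put $a=\dim Y$ and fix a large prime $q$. We describe the construction for the limit model, and return to the sequence at the end.

\subsection*{A. The Horizontal Manifold.}

Suppose finitely many rays leave the origin of $\R^2$, with consecutive angles less than $\pi$. Take their $w/2$-neighborhood and attach a flat strip of width $w/2$ along each boundary component. The resulting cone points have angle greater than $2\pi$, and we smooth them with nonpositive curvature. We call the result a {\it ribbon disc}. It has geodesic boundary and is flat near the rays. For small $w$, its ends beyond distance $0.1$ along the rays are flat half-strips of width $2w$. We use one $w$ for all ribbon discs, and extend each by an open flat collar.

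A {\it chamber} is a product $Y\times\Delta$, where $\Delta$ is a ribbon disc. It has one end, called a {\it gate}, for each relation. Between any two consecutive gates it has one further end for each $z\in V$. The surfaces $\{p_z\}\times\Delta$ are its {\it sheets}. A {\it flower} is the product of $\R^a$ with a ribbon disc, and its center is called a {\it tip}.

We join ends by {\it bands}. A band is the product of a manifold from Lemma \ref{neck} with an interval, whose coordinate we call $\sigma'$. Start with two chambers and add the following.
\begin{itemize}
\item For each relation, a band joining its two gates, made from the two embeddings of its ball $P$. It contains flat strips joining the sheet $z\in S$ of the first chamber to the sheet $\psi z$ of the second. Identity bands are products.
\item For each end labelled $z$, a band leading to a new flower, made from $(Y,p_z)$ and $(\R^a,0)$. We call it a {\it finger}, and say that the tip belongs to the sheet $z$. The finger leaves the tip in the direction $e_1+e_2$.
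\end{itemize}
Pass to the double cover that changes sheets across one identity band and no other band. Let $\tau$ be its deck transformation and $\cY$ its set of tips.

A {\it horizontal type} consists of two tips belonging to different sheets, one of the vectors $\pm e_1,\pm e_2$ at each of them, and a sign. A {\it vertical type} consists of an ordered pair of such vectors and a sign. Choose $k\in[q/2,q)$ divisible by the number of types of each kind.

In the plane $\mathbb F_q^2$ choose $k$ columns and $k$ finite slopes. Distribute the horizontal types equally among these columns, and the vertical types equally among these slopes. From now on $s$ denotes a point of a chosen column and $t$ a line of a chosen slope. Each $t$ contains equally many points of every horizontal type. Each $s$ lies on equally many lines of every vertical type.

For each $s$, join the two flowers of its type by a flat {\it main band}. It should contain a geodesic of length 1 between the tips, also denoted $s$, and it should identify the factors $\R^a$ by the sign of $s$. Add the $\tau$-images of these bands too. We choose the initial directions of the geodesics $s$ within $q^{-2}$ of those given by their types, with sum zero at each tip. A generic such choice makes all directions at a tip distinct, including those of the $\tau$-images. These directions determine the ribbon discs of the flowers.

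Let $W$ be the resulting nonpositively curved manifold. The sheets, the central surfaces of the flowers, and the connecting strips form a totally geodesic surface. Truncating its unused ends gives a compact locally convex surface $\Sigma^+$. Near $\Sigma^+$ there is a smooth $\tau$-invariant convex function $F\ge0$ that vanishes exactly on $\Sigma^+$. To define it, take the squared distance to a slight extension of $\Sigma^+$. Then, for each boundary geodesic, add a convex function of the signed distance past it that vanishes on the inner side.

In each band choose a compact $\sigma$-interval containing the non-product part in its interior. We call the part over this interval the {\it neck}. Assign to the relation necks distinct points of one unused column of $\mathbb F_q^2$. A line $t$ {\it carries} the necks of its points $s$. If its sign is positive, it also carries all finger necks, and the relation neck assigned to a point of $t$ if there is one. It carries no other neck.

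\subsection*{B. The Domain $N$.}

Take ribbon discs $D_0$ and $D_1$. For each $t$, join them by a flat strip containing a geodesic $t$ of length 1 between their centers. The two initial directions of $t$ are within $q^{-2}$ of those of its type. At each center the directions have sum zero, and no two are equal or opposite. Give $D_0$ the opposite ends as well, so that it is centrally symmetric, and attach a symmetric copy of $D_1$ by strips $-t$. The strip $-t$ carries the $\tau$-images of the necks carried by $t$.

Call this surface $\Theta$. Let $e$ be the length coordinate on its strips, measured from the center of $D_0$. Let $\kappa\ge0$ be a symmetric convex function on a collar extension of $\Theta$ that vanishes exactly on $\Theta$. Put $\hat F=F+\kappa$.

On $W\times\Theta$ we use the product metric, with one change near $\Sigma^+\times\Theta$: replace $de^2$ by $(1+\chi(e)\hat F)^2de^2$. Here $\chi\ge0$ is a fixed function, positive exactly on $(0.5,0.7)$. By \eqref{curv} the curvature remains nonpositive, and $\Sigma^+\times\Theta$ remains a totally geodesic product. All choices below are invariant under the free involution $\iota=(\tau,-1)$.

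A function on $W$ is {\it neck-convex} if it is strictly convex off the necks, and its Hessian is positive definite on $\ker d\sigma$ over the necks. In the product part of a neck this means strict convexity on each slice, so such functions can be interpolated in $\sigma$. In the remaining part, a function independent of $\sigma$ is neck-convex as soon as it is strictly convex on each slice.

For each strip $t$ choose a neck-convex function $m_t$. If $t$ carries a relation neck, we also require strict convexity near $\Sigma^+$ over that neck. To construct $m_t$, use sums of squared distance functions on the factors of chambers and flowers, and interpolate to the functions of Lemma \ref{neck}(c), with $\sigma'^2$ added. For the distinguished neck, consider the surface formed by its strip and the two adjacent discs $\Delta$. Use on this factor a large multiple of the squared distance from the midpoint of the strip. Lemma \ref{neck}(a) gives strict convexity along $P$ times the strip, and we shrink $U$ accordingly. On flowers and main bands we take $m_t$ even in $\R^a$.

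Let $\{\vartheta_t\}$ be a partition of unity on $\Theta$ with $\vartheta_t=1$ on the strip $t$. Let $\mu$ be the squared distance to the center on each disc, interpolated on the strips in the range $0.55\le e\le0.65$. For large $\Lambda$, the function
$$m=\sum_t\vartheta_tm_t+\Lambda\mu$$
has positive definite Hessian, subject to two restrictions. Over necks we must restrict to $\ker d\sigma$, and for $e\in[0.55,0.65]$ we must restrict to $\ker de$. The first restriction is unnecessary near $\Sigma^+$ over a relation neck and a strip that carries it. These statements also hold in the warped metric sufficiently near $\Sigma^+\times\Theta$.

By Fact 1, Lemma \ref{neck}(c) and interpolation, there is a neck-convex function $\rho_0$ on the chambers and relation bands with the following properties. It is negative on $\conv\{p_z\}\times\Delta$ up to the necks, and on $\conv\{p_z:z\in S\}$ times the strip of each relation. Its sublevel set, truncated by inequalities $\sigma\le\sigma_1$ before the finger necks, is a compact set $A_0$. We truncate the unused ends of $\Sigma^+$ earlier than this, so that $\Sigma^+$ meets $\p A_0$ only along fingers.

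For $0<\delta\ll\delta_1\ll1$ put
$$A=A_0\times\{\kappa\le\delta_1,\ e\le0.4\},\qquad B=\{\hat F\le\delta\},$$
where the second factor of $A$ is the region around $D_0$. For each strip and each neck that it does not carry, remove from $A\cup B$ the {\it hole}
$$\{\sigma_-<\sigma<\sigma_+,\quad 0.2<e<0.8\}.$$
Here $(\sigma_-,\sigma_+)$ is slightly larger than the neck.

Over a strip of negative sign all fingers have now been cut. There we cut the part lying over flowers and main bands along $e=0.6$, and reglue it by $-1$ on $\R^a$. This preserves the metric, $\hat F$ and $m$. Call the result $\tilde N$.

\begin{lem}
After a small perturbation and rounding of corners, $\p\tilde N$ is almost convex.
\end{lem}
\begin{proof}
The defining functions are $\rho_0$, $\sigma-\sigma_1$, $\kappa-\delta_1$, $e-0.4$, $\hat F-\delta$, and the coordinate functions bounding the holes. Their active differentials are positive on a common outward vector. All except $\rho_0$ are convex. For the sides $\sigma=\sigma_\pm$ this uses that $F$ is independent of $\sigma$ there. Add $\lambda m$ to each function, with $\lambda>0$ small.

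If $e\notin[0.55,0.65]$, all the new Hessians are positive definite off the necks, and on $\ker d\sigma$ over the necks.

If $e\in[0.55,0.65]$, only $\p B$ and the sides of holes occur. On $\p B$ the form $\Hess\hat F$ has no cross terms with $\p_e$, and it is positive on $\p_e$ because $\chi>0$. Its kernel therefore lies in $\ker de$. So $\hat F+\lambda m$ has the same positivity as before. The sides of holes lie off the necks, and their new Hessians are positive definite on $\ker de$. This verifies Lemma \ref{round}(a) away from the reentrant corners.

The reentrant corners form two disjoint sets. The corners of the holes lie off the necks, at $e=0.2$ and $e=0.8$. The set $\p A\cap\p B$ has $e\le0.4$, and lies either off the necks, or near $\Sigma^+$ over a relation neck and a strip carrying it. In the latter case $\rho_0$ is inactive. At all these points $m$ is strictly convex, and so are all active perturbed functions. Lemma \ref{round}(b) applies.
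\end{proof}

Put $N=\tilde N/\iota$. It has dimension $a+4$.

\subsection*{C. The Fundamental Group.}

Let $\cG$ be the graph whose vertices are the chambers and flowers of $W/\tau$ and whose edges are its bands. Let $\cS$ be the graph whose vertices are the sheets and flowers of $W$ and whose edges are the strips of $\Sigma^+$. The natural map $\cS\to\cG$ is an immersion. Let $\cS_t\subset\cS$ consist of all vertices and of the edges whose necks are carried by $t$.

Cut $N$ along $e=0.5$ and project each side to its horizontal factor. The fibers are contractible. It follows that $N$ is homotopy equivalent to the graph of spaces with vertex spaces $\cG$ and $\cS$, whose edge spaces are the components of the $\cS_t$.

\begin{lem}\label{mal}
Suppose two nontrivial immersed closed paths, in $\cS_t$ and in $\cS_{t'}$, have the same projection to $\cG$. Then they coincide and $t=t'$. Consequently $\pi_1N$ is hyperbolic.
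\end{lem}
\begin{proof}
Without its main edges, $\cS_t$ is a forest. It consists of a matching between sheets, possibly with pendant fingers. So both paths contain a main edge. Distinct edges $s$ have distinct images in $\cG$, so the paths share an edge. Since $\cS\to\cG$ is an immersion, they coincide.

Distinct lines share at most one point. Hence for $t\ne t'$ the edges of $\cS_t\cap\cS_{t'}$ other than fingers are at most one main edge, or else the strips over one relation neck. A main edge joins tips of different sheets, so $\cS_t\cap\cS_{t'}$ is a forest. Thus $t=t'$.

The edge groups therefore form a malnormal family of finitely generated subgroups in each of the two free vertex groups. The combination theorem \cite{BF} gives hyperbolicity.
\end{proof}

Now use the $i$-th model, with the same ribbon discs, flowers and main bands. By Lemma \ref{neck} the metrics and gluing maps converge as $i\to\infty$. For large $i$ we may therefore regard them as a convergent sequence of nonpositively curved metrics on the fixed manifold $N$. They are independent of $i$ over the flowers and main bands.

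Let $\mathcal L$ be the flat line bundle over $N$ whose holonomy along a loop is the product of the signs of the main necks and vertical strips that the loop crosses. Apply Proposition \ref{close} to the sum of $n-a-4\ge3$ copies of $\mathcal L$. This defines $M$ and the metrics $g_i\to g_\infty$.

\Sec{Persistence of the Pattern.}

In this section the constants $c,C$ depend on the pattern, but not on $q$ or $n$. Once $q$ is fixed, $\cU$ is shrunk as needed. Let $g\in\cU$.

\subsection*{A. The Squares Stay Flat.}

For $g_\infty$, each flag $s\in t$ gives a flat totally geodesic unit square $s\times t$. The Jacobi operators along these squares are bounded independently of $q$ and $n$. Their corners are among the points $(y,l)$, where $y\in\cY$ and $l\in\{0,1\}$ stands for the center of $D_l$. The tangent space there is $E_1\oplus E_2\oplus E_3$. Here $E_1=\R^2$ is tangent to $\Sigma^+$, $E_2=\R^2$ is tangent to $\Theta$, and $E_3$ is normal to both.

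For $g$ we move these corners slightly and join them by $g$-geodesics. The Gram--Schmidt process identifies the tangent spaces at the new corners isometrically with $E_1\oplus E_2\oplus E_3$. Let $u_s^{yl}$ and $v_t^{yl}$ be the initial velocities at $(y,l)$ of the edges $s$ and $t$, parametrized by $[0,1]$. Put $u_s^{yl}=0$ if $y$ is not an endpoint of $s$.

For a family $\xi$ of vectors at the corners, let $D_s\xi$ be the difference of its values at the two ends of $s$, compared by parallel transport. Define $D_t\xi$ in the same way. Then
\begin{equation}\label{gap}
\sum_{s\in t}|D_s\xi|^2\ge cq|\xi|^2,\qquad\sum_{t\ni s}|D_t\xi|^2\ge cq|\xi|^2 .
\end{equation}
In the first inequality, $t$ and $l$ are fixed and the $E_2$-components of $(\xi^y)_{y\in\cY}$ have mean zero. In the second, $s$ and $y$ are fixed and the $E_1$-components of $(\xi^0,\xi^1)$ have mean zero.

It suffices to check \eqref{gap} for $g_\infty$, where the three components separate. Consider the first inequality. On $E_1$, take the component of $D_s\xi$ along $s$, and use all choices of $\pm e_1,\pm e_2$. On $E_2$ the transport is trivial, and the types connect all tips. On $E_3$ the transport is $\pm1$, and both signs occur. Every type occurs at least $cq$ times. The second inequality is checked in the same way, with $E_1$ and $E_2$ exchanged.

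We fix the positions of the corners by requiring, at each of them,
\begin{equation}\label{gauge}
\Big(\sum_su_s\Big)_{E_1}=0,\qquad\Big(\sum_tv_t\Big)_{E_2}=0,\qquad\Big(\sum_su_s+\sum_tv_t\Big)_{E_3}=0 .
\end{equation}
The original corners satisfy these equations for all $g_i$. At $g_\infty$ the linearization is block diagonal. Up to sign, its blocks are the Hessians of the horizontal energy on $E_1$, the vertical energy on $E_2$, and the total energy on $E_3$. They are positive definite by \eqref{gap}. The implicit function theorem gives a solution depending continuously on $g$.

Let $\bar u_s^y$ be the mean over $l$ of the $E_1$-component of $u_s^{yl}$. Let $\bar v_t^l$ be the mean over $y$ of the $E_2$-component of $v_t^{yl}$. Put $U_s=(\bar u^y_s)_y$ and $V_t=(\bar v_t^l)_l$. These vectors are within $Cq^{-2}$ of those given by the types. Hence
\begin{equation}\label{frame}
\sum_{s\in t}\la\alpha,U_s\ra^2\ge cq|\alpha|^2,\qquad\Big|\sum_{s\in t}U_s\Big|\le C/q,
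\end{equation}
and the same holds for the $V_t$ with $t\ni s$.

For functions on points or on lines, $\|\cdot\|$ denotes the $\ell^2$ norm. If $\phi(s)$ and $\phi'(t)$ are vector valued and one of them has sum zero, then
\begin{equation}\label{mix}
\Big|\sum_{\rm flags}\la\phi(s),\phi'(t)\ra\Big|\le\sqrt q\,\|\phi\|\,\|\phi'\| .
\end{equation}
Indeed, summing over all nonvertical lines gives
$$\sum_t\Big|\sum_{s\in t}\phi(s)\Big|^2=q\|\phi\|^2+\Big|\sum_s\phi(s)\Big|^2-\sum_{\rm columns}\Big|\sum_{s\in\rm column}\phi(s)\Big|^2 .$$
So our regular bipartite incidence graph has second singular value at most $\sqrt q$.

For a flag put $b(s,t)=\sum_{y,l}\la u_s^{yl},v_t^{yl}\ra$. Rule its quadrilateral in $\tilde M$ by geodesics in the $t$-direction. Let $T$ be their velocity and $S$ the variation field. The first and second variation formulas give
$$b(s,t)=\iint|\nabla_ST|^2-R(S,T,T,S)\ \ge0 .$$
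We have $\nabla_T\nabla_ST=R(T,S)T$. Since the Jacobi operator is semidefinite, $|R(S,T)T|^2\le C|R(S,T,T,S)|$. Integrating along the rulings bounds $\int|\nabla_ST|^2$ on either $s$-edge by $Cb(s,t)$. Using the other ruling as well, we obtain on all four edges
\begin{equation}\label{quad}
|D_sv_t|^2\le Cb(s,t),\qquad|D_tu_s|^2\le Cb(s,t).
\end{equation}
If $b(s,t)=0$, the quadrilateral bounds a flat parallelogram.

\begin{prop}\label{lock}
If $q$ is large, then $b(s,t)=0$ for all flags. Moreover there are linear maps $A^{yl},B^{yl}$ such that $u_s^{yl}=A^{yl}\bar u_s^y$ and $v_t^{yl}=B^{yl}\bar v_t^l$ for all $s,t$.
\end{prop}
\begin{proof}
Put $\mathcal D=\sum_{\rm flags}b(s,t)$. By least squares, write
$$u_s^{yl}=A^{yl}\bar u_s^y+r_s^{yl},\quad\sum_sr_s^{yl}\otimes\bar u_s^y=0,\qquad
v_t^{yl}=B^{yl}\bar v_t^l+\tilde r_t^{yl},\quad\sum_t\tilde r_t^{yl}\otimes\bar v_t^l=0 .$$
These decompositions are unique. Averaging them shows that the $E_1$-components of $r_s$ have mean zero over $l$, and that the $E_2$-components of $\tilde r_t$ have mean zero over $y$.

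{\it Step 1: the remainders.} Fix $y$. Then $D_tu_s=N_t\bar u_s^y+D_tr_s$, where $N_t=D_tA$ does not depend on $s$. Square and sum over flags. The two square terms are bounded below by \eqref{frame} and \eqref{gap}. The cross term pairs $r_s\otimes\bar u_s^y$, which has sum zero, with $D_t^*N_t$. Thus \eqref{quad} and \eqref{mix} give
$$C\mathcal D\ge cq\|N\|^2+cq\|r^y\|^2-C\sqrt q\,\|N\|\,\|r^y\| .$$
The same argument applies with points and lines exchanged. For large $q$ we get
\begin{equation}\label{rem}
\|r\|^2+\|\tilde r\|^2\le C\mathcal D/q .
\end{equation}

Now split $b=b_0+b_1$, where for suitable vectors $\alpha_t,\beta_s$
$$b_0(s,t)=\la\alpha_t,U_s\ra+\la\beta_s,V_t\ra,\qquad b_1(s,t)=\sum_{y,l}\la r_s^{yl},\tilde r_t^{yl}\ra .$$

{\it Step 2: the term $b_1$.} By \eqref{gauge}, $\sum_s\bar u_s=0$ and $\sum_t\bar v_t=0$. So at each corner $\sum r_s=\sum u_s$ and $\sum\tilde r_t=\sum v_t$. By \eqref{gauge} again, these two vectors have nonpositive inner product. Separating off the means and using \eqref{mix} and \eqref{rem}, we find
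$$\sum_{\rm flags}b_1\le\sqrt q\,\|r\|\,\|\tilde r\|\le Cq^{-1/2}\mathcal D .$$
Also $\|b_1\|\le\|r\|\,\|\tilde r\|$, and $\|b\|\le\mathcal D$ because $b\ge0$. Hence $\|b_0\|\le C\mathcal D$, the norms being taken over flags.

{\it Step 3: the term $b_0$.} A part of $\beta_s$ that is linear in $U_s$ can be absorbed into $\alpha_t$. So we may assume $\sum_s\beta_s\otimes U_s=0$. By \eqref{frame} and \eqref{mix},
$$\|b_0\|^2\ge cq(\|\alpha\|^2+\|\beta\|^2)-C\sqrt q\,\|\alpha\|\,\|\beta\| .$$
There are at most $q^2$ points and $q^2$ lines. The second part of \eqref{frame} therefore gives
$$\Big|\sum_{\rm flags}b_0\Big|\le C(\|\alpha\|+\|\beta\|)\le Cq^{-1/2}\mathcal D .$$

Altogether $\mathcal D\le Cq^{-1/2}\mathcal D$. For large $q$ this forces $\mathcal D=0$, and then $r=\tilde r=0$ by \eqref{rem}.
\end{proof}

We fix such a $q$. The flat parallelograms prove part (c) of Theorem \ref{enc}.

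\subsection*{B. The Surface Stays Totally Geodesic.}

Cut $\Sigma^+$ along all main bands and their $\tau$-images. In the universal cover of each component take the convex hull of the tips. These hulls descend to a compact surface $\Sigma$. At a tip, all geodesics to other tips leave between the two rays adjacent to the finger. So each tip is a corner of $\Sigma$ with angle less than $\pi$.

The surface $\Sigma$ is tiled by convex geodesic polygons, which we call {\it cells}. For each sheet there is the hull of its tips. For each relation strip there is the hull of the four tips adjacent to its two gates.

\begin{prop}\label{surf}
For $g\in\cU$, the map $\Sigma\to M$ given by the center of $D_0$ can be perturbed to a totally geodesic, locally convex immersion. It depends continuously on $g$, and for $g=g_i$ it is the original surface.
\end{prop}
\begin{proof}
For a relation neck $j$, let $T_j$ be the set of lines carrying it. Every vertical type of positive sign occurs equally often in $T_j$. So the $V_t$ with $t\in T_j$ positively span $E_2\oplus E_2$. Choose $w_t>0$ with $\sum_{T_j}w_tV_t=0$. By Proposition \ref{lock},
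$$\sum_{t\in T_j}w_tv_t^{yl}=0\qquad\text{for all }y,l .$$
Thus at every tip the graph with two vertices and edges $T_j$ is mapped harmonically to $M$, with weights that do not depend on the tip.

Consider a cell. If it crosses a relation neck, let $j$ be that neck. Otherwise let $j$ be any relation neck. The product of the cell with this graph maps to $N$. So the vertices of a lift of the cell give critical points of one convex function
$$(o_0,o_1)\longmapsto\sum_{t\in T_j}w_t\,d(o_0,\gamma_to_1)^2$$
on $\tilde M\times\tilde M$, for fixed $\gamma_t\in\pi_1M$. The set of its minima is convex. Let $\mathcal H$ be its projection to the first factor, which is also convex.

A segment of minima starting at the tip $y$ gives a pair $(\xi^0,\xi^1)$ that extends to a parallel Jacobi field along every $t\in T_j$. For $g_\infty$ such pairs form a space of dimension 2. Indeed, their $E_2$-components vanish because the $V_t$ span. Their $E_3$-components vanish because of the negative curvature created by the warping and by the conformal factor. By semicontinuity the dimension is at most 2 for $g$.

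On the other hand, the flat parallelograms show that $(A^{y0}\bar u,A^{y1}\bar u)$ is such a pair for every $\bar u\in E_1$, since the $\bar u_s^y$ with $s\in t$ span $E_1$. Hence
$$\mathcal H\subset\exp_{(y,0)}(A^{y0}E_1),$$
and the right side does not depend on the cell at $y$.

The perturbed vertices of each cell therefore span a totally geodesic convex polygon close to the original one. Two adjacent polygons lie in a common smooth surface, on opposite sides of their shared edge. The total angles at the tips remain less than $\pi$. The union of the polygons is the required immersion.
\end{proof}

\subsection*{C. Proof of Theorem \ref{enc}.}

A non-cyclic subgroup $H$ of $\pi_1M$ has no fixed point at infinity, so Fact 3 applies to it. Its minimal convex sets have dimension at least 2, and two distinct ones span a set of dimension at least 3. We will use the following consequence repeatedly.
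\begin{equation}\label{uniq}
\text{\it A closed convex $H$-invariant surface contains exactly one minimal set.}
\end{equation}

Let $H_0$ be the free group of rank two carried by the two chambers and the three identity bands in $W/\tau$. Each $z\in V$ determines a component of $\Sigma/\tau$ and an $H_0$-invariant lift $S_z\subset\tilde M$. Let $G_z$ be the fundamental group of this component, acting on $S_z$. The double cover $\Sigma$ corresponds to a subgroup $G_z'$ of index two.

By Proposition \ref{surf}, there are two $g$-convex $G_z'$-invariant surfaces near $S_z$, exchanged by $G_z\setminus G_z'$. Their minimal $G_z'$-sets are parallel. The parallel copy midway between them is a $G_z$-invariant convex surface $S_z(g)$. This construction applies equivariantly to all lifts of components of $\Sigma/\tau$.

Let $C_z(g)$ be the minimal $H_0$-set in $S_z(g)$. By Fact 3 these sets are slices of one product. For $g=g_i$ they are the sets $\{p_z^i\}\times C$, where $C$ is the convex core in the universal cover of the surface formed by the two discs $\Delta$ and the identity strips.

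Fix $z_0\in V$ and $o\in C$. Let $p_{z_0}(g)$ be the projection of $(p_{z_0}^\infty,o)$ to $C_{z_0}(g)$. Let $p_z(g)$ be the projection of $p_{z_0}(g)$ to $C_z(g)$. Then
$$d(p_z(g),p_{z'}(g))=d(C_z(g),C_{z'}(g)).$$

{\it Continuity.} Consider a sequence of metrics converging to $g\in\cU$. All the convex sets above contain an axis of a fixed nontrivial element of $H_0\cap G_z'$. By stability of quasi-geodesics they meet a fixed compact set, so they converge along a subsequence.

By Proposition \ref{surf}, the limits of the minimal $G_z'$-sets lie in the corresponding surfaces for $g$. By \eqref{uniq} they contain the minimal sets for $g$. Parallelism passes to limits. Hence the limit of the middle surfaces is a convex surface containing $S_z(g)$. By \eqref{uniq} again, the limits of the sets $C_z$ contain the $C_z(g)$. These limits are parallel to one another, and a parallel copy of a minimal set is minimal. So their mutual distances are those of the $C_z(g)$. This proves (a). When $g=g_\infty$, the limits contain the points $(p_z^\infty,o)$, and (b) follows.

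{\it The isometries.} Consider a relation $(S,\psi,d)$. Let $\gamma\in\pi_1M$ be represented by a loop that crosses its band and returns through an identity band. Put $H=\la H_0,\gamma H_0\gamma^{-1}\ra$. For $z\in S$, the strip in this band gives $S_z=\gamma S_{\psi z}$. So $S_z(g)=\gamma S_{\psi z}(g)$ is $H$-invariant.

Write the union of the minimal $H$-sets as $C'\times T$, and let $C'\times\{\zeta_z\}$ be the one in $S_z(g)$. By \eqref{uniq} there are subsets $C_1,C_2\subset C'$, independent of $z\in S$, with
$$C_z(g)=C_1\times\{\zeta_z\},\qquad\gamma C_{\psi z}(g)=C_2\times\{\zeta_z\}.$$
Our points correspond to one another under nearest point projections. Therefore, for some $o_1,o_2\in C'$,
$$p_z(g)=(o_1,\zeta_z),\qquad\gamma p_{\psi z}(g)=(o_2,\zeta_z).$$
Both convex hulls are isometric to $\conv\{\zeta_z:z\in S\}$, compatibly with $\psi$.

{\it The dimension.} Suppose this hull had dimension greater than $d$ for a sequence of metrics tending to $g_\infty$. Fix $z\in S$. Vectors tangent to $T$ at $\zeta_z$ give $H$-invariant normal fields along $C'\times\{\zeta_z\}$, which are parallel Jacobi fields along all its geodesics. In the limit we obtain a space of dimension $d+1$ of such fields along the geodesics from $p_z(g_\infty)$ to its $H_0$-translates and to $\gamma p_{\psi z}(g_\infty)$.

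These fields are normal to $\Sigma$. Their components tangent to $\Theta$ vanish, because some element of $H_0$ has holonomy $-1$ on that plane. Their components in the copies of $\mathcal L$ vanish, because of the conformal factor. So they are tangent to $Y$. The last geodesic crosses the neck of the relation, and Lemma \ref{neck}(b) makes them tangent to $P$. This contradicts $\dim P=d$.

Thus $(p_z(g))$ is a realization once $\cU$ is small enough. The remaining assertion of Theorem \ref{enc} is proved in the appendix.\qed

\section*{Appendix A. A Negatively Curved Metric on $M$.}

By Proposition \ref{close}, it suffices to give $N^\sharp$ a negatively curved metric with strictly convex boundary when $n$ is large. The group $\pi_1N$ does not depend on $n$.

\medskip\noindent{\bf Step 1.} {\it There is a convex cocompact hyperbolic manifold $Y_0\simeq\cG$ in which the convex cores of the nontrivial edge groups are embedded and disjoint.}

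Delete all hanging trees from the non-simply connected components of the $\cS_t$. By Hall's theorem \cite{St}, there is a finite regular cover $\cG'$ of $\cG$, without loops, in which all their elevations are embedded subgraphs. By Lemma \ref{mal}, distinct elevations meet in forests.

Take hyperbolic space in the hyperboloid model, with one spatial coordinate $x_e$ for each edge $e$ of $\cG'$. For each vertex take a copy of this space. For each edge $e$ at that vertex, remove the half-space orthogonal to the positive $x_e$-axis at a fixed large distance from the origin. Glue corresponding boundary hyperplanes by the identity. The result is a convex cocompact hyperbolic manifold on which the deck group acts freely. Let $Y_0$ be the quotient.

For an elevation $\Gamma$, let $O_\Gamma$ be the union, over its vertices, of the sets
$$\{x_e\ge0\text{ for }e\in\Gamma,\quad x_e=0\text{ for }e\notin\Gamma\}.$$
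This set is locally convex and homotopy equivalent to $\Gamma$. So it contains an embedded copy of the convex core $C_\Gamma$.

Suppose that $C_\Gamma$ meets $O_{\Gamma'}$, with $\Gamma'\ne\Gamma$. In the universal cover, the intersection of two lifts is a face of $\tilde C_\Gamma$, cut out by the vanishing of nonnegative coordinates. It is compact because $\Gamma\cap\Gamma'$ is a forest. It therefore contains an extreme point of $\tilde C_\Gamma$. But the convex hull of a limit set has no extreme point in hyperbolic space. So the cores are disjoint, and Step 1 follows.

\medskip\noindent{\bf Step 2.} {\it There is a compact negatively curved manifold $N'\simeq N$ with strictly convex boundary.}

Let $Y_1$ be the cover of $Y_0$ corresponding to $\cS$, and let $h_l$ be the metric of $Y_l$. Each core of Step 1 lifts to $Y_1$. For each simply connected edge space choose a new point in each $Y_l$. These cores and points have small disjoint neighborhoods $O$ with strictly convex boundary, identified isometrically in $Y_0$ and $Y_1$.

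Choose functions $u$ on the $Y_l$ that agree near these neighborhoods, are negative in their interiors and positive outside them, and have 0 as a regular value. We require $\Hess u-uh_l>0$ near $O$. A convex function of the signed distance to $\p O$, constant further inside, has this property. Choose $\psi\ge0$, vanishing near the sets $O$, so that $\Hess u-(u-\psi)h_l>0$ everywhere.

For small $\epsilon$, the metric $dz^2+\cosh^2(z-\epsilon\psi)h_0$ on $Y_0\times\R$ is negatively curved on any given compact set. The boundary of $\{z\ge\epsilon u\}$ has second fundamental form
$$\epsilon\big(\Hess u-(u-\psi)h_0\big)+O(\epsilon^2).$$
Intersect this domain with a large compact strictly convex neighborhood of the core of $Y_0$. Do the same for $Y_1$ with $z$ replaced by $-z$. Glue the two domains along the lenses $\{|z|\le-\epsilon u\}$, near which their metrics agree.

The union has the homotopy type of the graph of spaces in Section 3C. At its reentrant corners exactly two strictly convex domains meet. Lemmas \ref{round} and \ref{ext} give $N'$.

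\medskip\noindent{\bf Step 3.} {\it Matching the smooth manifolds.}

The manifold $N$ has the homotopy type of a finite 2-complex. So for $n\ge\dim N'+3$ there is a vector bundle over $N'$ whose total space has dimension $n$ and the stable tangent bundle of $N^\sharp$.

Give it a connection metric, and multiply by $e^{2\Lambda|\xi|^2}$ with $\Lambda$ large. By \eqref{conf} the curvature is negative near the totally geodesic zero section; compare \cite{An,WZ}. By Fact 1 its disc bundle, with rounded corners, has a negatively curved metric with strictly convex boundary.

This disc bundle and $N^\sharp$ both have boundary inclusions that are isomorphisms on $\pi_1$. Since $Wh(\pi_1N)=0$, they are $n$-dimensional thickenings of the same 2-complex. For $n\ge6$, such thickenings are classified up to diffeomorphism by their stable tangent bundles \cite{W}. So the two manifolds are diffeomorphic.\qed

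\end{document}
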